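\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amscd}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bD}{\mathbb D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\CC}{\mathrm{C}^{\bullet}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\an}{\mathrm{an}}

\begin{document}
\title[A Local-Global Principle for Cohomology]{A Local-Global Principle for the Cohomology of Arithmetic Groups over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple simply connected group, possibly anisotropic, over a global field $K$ of characteristic $p>0$. We establish a local-global formula for the mod $\ell$ cohomology ($\ell\neq p$) of its principal $S$-congruence subgroups in all degrees below the $S$-rank. It follows that if $G$ is isotropic at every place, then the Schur multiplier of $G(K)$ is $K_2(K)$ up to $p$-torsion.
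\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be the function field of a smooth projective geometrically connected curve $C$ over a finite field $\bF_q$ of characteristic $p$, and let $G$ be an absolutely almost simple simply connected $K$-group. Much of what is known about the abstract group $G(K)$ takes the form of local-global principles. The Margulis--Platonov conjecture describes its normal subgroups in terms of the groups $G(K_v)$ (see \cite[Ch.~9]{PlR}; a proof of the remaining cases is announced in \cite{OAI}). The computation of the metaplectic kernel \cite{PR} tells which central extensions of the adele group split over $G(K)$. In both problems the hard groups are the anisotropic ones, which are of type $A$ \cite{Ha1}, and both have relied on the multinorm principle, as Pollio and Rapinchuk recount in \cite{PoR}. In cohomological terms, the first result gives $H^1(G(K))$ and the second gives the adelic part of $H^2(G(K))$. Here we prove a local-global principle for all degrees.

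With rational coefficients, the cohomology of an $S$-arithmetic subgroup of $G(K)$ vanishes in positive degrees below the $S$-rank, by work of Garland, Casselman and Harder (see \cite{Ga}, \cite{Ha2}). Their methods do not detect torsion. The Schur multiplier $H_2(G(K),\bZ)$ was found for split groups by Matsumoto \cite{Ma} and studied for quasi-split groups by Deodhar \cite{De}, using presentations by unipotent elements. For anisotropic $G$ there are no such elements, and we know of no computation of this group in the literature.

Fix a prime $\ell\ne p$, and put $\Lambda=\bF_\ell$ and $k=\overline{\bF}_q$. Let $S$ be a nonempty finite set of places at each of which $G$ is isotropic, and set
\[
r_v=\mathrm{rk}_{K_v}G,\qquad r=\sum_{v\in S}r_v,\qquad m=|S|,\qquad G_S=\prod_{v\in S}G(K_v).
\]
Choose a parahoric group scheme $\cG$ over $C$ with generic fiber $G$, and an effective divisor $N$ (possibly zero) disjoint from $S$. Define group ind-schemes over $\bF_q$ by
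\[
\bG(R)=\mathrm{Ker}\big(\cG((C\setminus S)_R)\to\cG(N_R)\big),\qquad L_v(R)=G(K_v\widehat\otimes R),\qquad L=\prod_{v\in S}L_v .
\]
Then $\Gamma=\Gamma(N)=\bG(\bF_q)$ is the principal $S$-congruence subgroup of level $N$, and $L(\bF_q)=G_S$.

For a group ind-scheme $\bH$ over $\bF_q$ with Frobenius endomorphism $\sigma$, let $[\bH]$ be the quotient stack of $\bH_k$ by the action $g\mapsto hg\sigma(h)^{-1}$. The orbit of $1$ gives a map $B\bH(\bF_q)\to[\bH]$. By Lang's theorem this is an isomorphism if $\bH$ is a connected algebraic group, a fact which underlies the computation of the cohomology of finite groups of Lie type \cite{Qu}, \cite{Fr}. Lang's theorem fails for both $\bG$ and $L$. Our main result says that, for cohomology below the rank, the global failure is entirely due to the local one. We write $\CC$ for cochains with coefficients in $\Lambda$ (\'etale for stacks, continuous for groups). Tensor products are derived.

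\vskip2mm

\noindent\textbf{Main Theorem.} \textit{The map
\begin{equation}\label{E:main}
\CC([\bG])\otimes_{\CC([L])}\CC(G_S)\longrightarrow \CC(\Gamma)
\end{equation}
induced by the square
\[
\begin{CD}
B\Gamma @>>> BG_S\\ @VVV @VVV\\ [\bG] @>>> [L]
\end{CD}
\]
is bijective on $H^i$ for $i<r$ and injective on $H^r$.}

\vskip2mm

The source of \eqref{E:main} does not involve $\Gamma$. By \eqref{E:HH} below, $\CC([\bG])$ is determined by $\CC(B\bG)$ with its Frobenius action, an object of the kind studied by Gaitsgory and Lurie \cite{GL}. It is an analog of the \'etale models of Dwyer and Friedlander \cite{DF}. The complex $\CC(G_S)$ is assembled from finite reductive groups. The range $i<r$ is sharp (\S4, Example 1). For $N=0$ the groups $\Gamma$ exhaust $G(K)$ as $S$ grows, so in the limit the theorem describes $H^i(G(K),\Lambda)$ for every $i$. We give two concrete consequences.

\vskip2mm

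\noindent\textbf{Corollary A.} \textit{For $i<r$, the group $H_i(\Gamma(N),\bZ[1/p])$ depends only on the support of $N$.}

\vskip2mm

\noindent\textbf{Corollary B.} \textit{Assume that $G$ is isotropic over $K_v$ for every $v$. Then the Brylinski--Deligne central extension of $G(K)$ \cite{BD} induces an isomorphism
\[
H_2(G(K),\bZ)[1/p]\simeq K_2(K).
\]}

We prove nothing about $p$-torsion or about number fields.

The Main Theorem will be deduced from a vanishing statement. Let $X$ be a stack of $\cG$-shtukas with bounded poles along $S$, and let $\partial X$ be the closed substack where the local isocrystal is trivial at some place of $S$ (see \S2 for the definitions).

\begin{proposition}\label{P:1}
If $H^i(X,\partial X;\Lambda)=0$ for all $i<r+m$ and all bounds on the poles, then the Main Theorem holds.
\end{proposition}

This is proved in \S2, and its hypothesis is verified in \S3. There we follow the strategy of Caraiani and Scholze \cite{CS} for Shimura varieties: we stratify by bundles on the Fargues--Fontaine curve and apply Artin vanishing to Igusa varieties. The foundations over function fields are due to Li-Huerta \cite{LH1}, \cite{LH2}. The difficulty is that $X$ is in general not proper, even when $G$ is anisotropic, so a substitute for the minimal compactification is needed. We construct one in the appendix from the Pl\"ucker coordinates of the Sato Grassmannian. The corollaries are proved in \S4.

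\section{Proof of Proposition \ref{P:1}}

Quotient stacks are formed in the fppf topology, cohomology is taken over $k$, and limits of complexes are derived. We write $D^{\geq a}$ for the complexes with no cohomology below degree $a$, and similarly $D^{\leq a}$. The normalized bar construction shows that for an algebra of cochains $A$,
\begin{equation}\label{E:bar}
H^0(A)=\Lambda,\ H^1(A)=0,\ M\in D^{\geq a},\ M'\in D^{\geq b}\ \Longrightarrow\ M\otimes_AM'\in D^{\geq a+b}.
\end{equation}

We recall the structure of $L_v$ (see \cite{PaR}, \cite{Ri}). Fix an Iwahori subgroup $I_v\subset L_v$ defined over $\bF_q$. Over $k$, the group $L_v$ is connected and is the union of the cells $I_vwI_v$, where $w$ runs through a Coxeter group $\mathsf W_v$. The quotient $L_v/I_v$ is ind-projective, and the image of $I_vwI_v$ in it is an affine space whose dimension is the length $|w|$. The Frobenius has $r_v+1$ orbits on the simple reflections. A set $J$ of orbits defines a subgroup $P_J\supset I_v$. It equals $L_v$ if $J$ consists of all orbits, and otherwise we call it a \emph{standard parahoric}. The groups of $\bF_q$-points of the standard parahorics are the stabilizers of the faces of a chamber, which is a strict fundamental domain for $G(K_v)$ on its building. For $T\subset S$ we write $L_T$ and $G_T$ for the products over $T$, and we put $I=\prod_{v\in S}I_v$.

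Let $L^+\subset L$ be the subgroup defined by $\cG$, and let $\Bun$ be the stack of $\cG$-torsors on $C$ trivialized over $N$.

\begin{lemma}\label{L:unif}
We have $\Bun=\bG\backslash L/L^+$ and $\Bun(\bF_q)=\Gamma\backslash G_S/L^+(\bF_q)$. The group $\bG$ is connected, and each $H^i(\bG,\Lambda)$ is finite.
\end{lemma}

\begin{proof}
For every $n$, each $\bF_{q^n}$-point of $\Bun$ is trivial over $C\setminus S$, level structure included. This follows from the triviality of $H^1(K\bF_{q^n},G)$ \cite{Ha1}, Lang's theorem and strong approximation \cite{Pr}. It gives the second formula. For $N=0$ the first formula is \cite[Theorem 1]{Hei}.

Suppose that the first formula holds for a given $N$. Since $L/L^+$ is connected, $\bG^{\circ}\backslash L/L^+$ is a connected \'etale $\pi_0(\bG)$-torsor over the smooth stack $\Bun$. Hence $\pi_0(\bG)$ is finite. For all $n$, every $\bF_{q^n}$-point of $\Bun$ lifts to this torsor, so $\pi_0(\bG)=1$ by the Lang--Weil estimate.

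In particular, the group $\bG_0$ of level zero is connected, so it is generated by irreducible subvarieties through $1$. By strong approximation, it maps onto the $k$-points of the algebraic group $Q\colon R\mapsto\cG(N_R)$. Thus a finite product of such subvarieties dominates $Q$. By generic flatness and translation,
\begin{equation}\label{E:onto}
\bG_0\longrightarrow Q\quad\text{is an epimorphism of fppf sheaves.}
\end{equation}
So the first formula, and with it the connectedness of $\bG$, holds for all $N$.

The Harder--Narasimhan stratification shows that $\Bun$ has quasi-compact open substacks whose complements have arbitrarily large codimension \cite[Ch.~5]{GL}. (This property does not depend on the model, since a common refinement of two models gives smooth surjections of finite type.) As $\Bun$ is smooth, each $H^i(\Bun,\Lambda)$ is finite. The same is true for $L/L^+$. Now induct on $i$ in the homology spectral sequence of the fibration $L/L^+\to\Bun$, whose fiber is the connected group $\bG$.
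\end{proof}

Call an ind-scheme \emph{good} if it has finite cohomology groups and is the union of a sequence of quasi-compact separated closed subschemes with finite cohomology groups. The groups $\bG$, $L_T$ and the parahorics $P\subset L_T$ are good, and so are the quotients $L_T/P$. We need the following form of the Eilenberg--Moore theorem.

\begin{lemma}\label{L:EM}
Let a good connected group $\bH$ act on a good ind-scheme $\Phi$. For every stack $\cY$ over $B\bH$,
\[
\CC(\cY)\otimes_{\CC(B\bH)}\CC(\bH\backslash\Phi)\simeq\CC\big(\cY\times_{B\bH}\bH\backslash\Phi\big).
\]
\end{lemma}

\begin{proof}
Let $f\colon\bH\backslash\Phi\to B\bH$ be the projection. An inverse sequence of finite groups with finite limit is pro-constant. So the K\"unneth formula shows that $Rf_*\Lambda$ commutes with base change. Its cohomology sheaves have finite rank, and they are constant because $\bH$ is connected. For a complex $\mathcal F$ on $B\bH$ consider the map
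\[
\CC(\cY)\otimes_{\CC(B\bH)}\CC(B\bH,\mathcal F)\longrightarrow\CC(\cY,\mathcal F).
\]
It is an isomorphism for $\mathcal F=\Lambda$, hence for $\tau^{<n}Rf_*\Lambda$. For $\tau^{\geq n}Rf_*\Lambda$ both sides lie in $D^{\geq n}$, by \eqref{E:bar}. Since $n$ is arbitrary, the lemma follows.
\end{proof}

The stack $[\bH]$ is the fixed point stack of $\sigma$ on $B\bH$, that is, the fiber product of the diagonal and the graph of $\sigma$. Applying the lemma to $\bH\times\bH$ acting on $\bH$, we obtain
\begin{equation}\label{E:HH}
\CC([\bH])\simeq\CC(B\bH)\otimes_{\CC(B\bH)\otimes\CC(B\bH)}\CC(B\bH).
\end{equation}
For a parahoric $P$, Lang's theorem gives $\CC([P])=\CC(P(\bF_q))$. Buildings are contractible, so
\begin{equation}\label{E:building}
\CC(G_T)=\lim_P\CC([P]),
\end{equation}
where $P\subset L_T$ runs through the finitely many products of standard parahorics.

\begin{lemma}\label{L:loc}
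The fiber of $\CC([L_v])\to\CC(G(K_v))$ lies in $D^{\geq 2r_v+2}$.
\end{lemma}

\begin{proof}
By \eqref{E:building}, this fiber is the total fiber of the cube $J\mapsto\CC([P_J])$. We compute $\CC([P_J])$ by descent along the pullback of $BI_v\to BP_J$. The $n$th term of the \v Cech nerve is the quotient of $P_J^{n+1}$ by $I_v^{n+1}$, acting by
\[
(g_0,\dots,g_n)\mapsto(h_0g_0h_1^{-1},\ h_1g_1h_2^{-1},\ \dots,\ h_ng_n\sigma(h_0)^{-1}).
\]
Limits preserve $D^{\geq a}$, so we may fix $n$ and divide by $h_1,\dots,h_n$ only. What remains is an $I_v$-torsor over the convolution variety $P_J\times^{I_v}\cdots\times^{I_v}P_J/I_v$. This variety is ind-proper, and it is paved by affine spaces of dimension $\sum|w_i|$ indexed by tuples $(w_0,\dots,w_n)$. The total fiber is the cohomology of the extension by zero from the cells that occur for no proper $J$. For such a cell, the elements $w_i$ together involve every orbit of simple reflections, so $\sum|w_i|\geq r_v+1$. The cell contributes in degrees at least $2\sum|w_i|$.
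\end{proof}

For $v\in S$ the group $G(K_v)$ is perfect, so the lemma gives $H^0([L])=\Lambda$ and $H^1([L])=0$. Thus \eqref{E:bar} applies to $A=\CC([L])$.

We now define $X$. Since $\bG$ does not depend on the choice of $\cG$ along $S$, we assume from now on that $L^+=I$. Let $X_\infty$ be the $k$-stack of pairs $(\cE,\varphi)$, where $\cE\in\Bun$ and $\varphi\colon\sigma^*\cE\to\cE$ is an isomorphism over $C\setminus S$ preserving the level structure. In a formal trivialization along $S$ we have $\varphi=g\sigma$ with $g=(g_v)\in L$. If $g\in IwI$, we say that $\varphi$ has \emph{position} $w$. A \emph{bound} is a set $\Omega=\prod\Omega_v$, where $\Omega_v\subset\mathsf W_v$ is finite, nonempty, $\sigma$-stable and closed downwards in the Bruhat order. It defines a closed substack $X=X_\Omega$ of $X_\infty$.

For $T\subset S$, let $\cY_T\subset[\bG]$ be the locus whose geometric points are $\sigma$-conjugate to $1$ in $L_T$. It is closed, by the semicontinuity of Newton polygons. Let $X_T$ be its preimage in $X$, and put $\partial X=\bigcup_{v\in S}X_{\{v\}}$.

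\vskip2mm

\noindent\textit{Proof of Proposition \ref{P:1}.} For $T\subset S$ and $P\subset L_T$ as in \eqref{E:building}, let $\cY(P)=[\bG]\times_{[L_T]}[P]$. This is the fixed point stack of $\sigma$ on $\bG\backslash L_T/P$. Consider the map of cubes, indexed by the subsets $T$ of $S$,
\[
B_T=\CC([\bG])\otimes_{\CC([L_T])}\CC(G_T)\ \longrightarrow\ A_T=\lim_P\CC(\cY(P)).
\]

Let $T=S$. By Lemma \ref{L:unif}, the stack $\bG\backslash L/P$ is algebraic, so $\cY(P)$ is the discrete groupoid $\Gamma\backslash G_S/P(\bF_q)$ of its $\bF_q$-points. Hence $A_S=\CC(\Gamma)$, and $B_S\to A_S$ is the map \eqref{E:main}.

Let $T\neq S$. The preimage $\bG_P$ of $P$ in $\bG$ is the group attached to the nonempty set $S\setminus T$ and another parahoric model. By Lemma \ref{L:unif} it is good and connected, and $B\bG_P=\bG\backslash L_T/P$. In particular $\cY(P)=[\bG_P]$. Lemma \ref{L:EM} gives
\[
\CC(B\bG_P)=\CC(B\bG)\otimes_{\CC(BL_T)}\CC(BP).
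\]
Pushouts of $E_\infty$-algebras commute with one another, so \eqref{E:HH} yields the same formula with $[\,\cdot\,]$ in place of $B(\cdot)$. Taking the finite limit over $P$, we see that $B_T\simeq A_T$.

It follows that the cone of \eqref{E:main} is the cone of the map between the total cofibers of the two cubes. The total cofiber of an $m$-cube is its total fiber shifted by $m$. By Lemma \ref{L:loc} and \eqref{E:bar}, the total fiber of $B$ lies in $D^{\geq2r+2m}$. We will show that the total fiber of $A$ lies in $D^{\geq r+m}$. The cone of \eqref{E:main} then lies in $D^{\geq r}$, which is the assertion of the Main Theorem.

First we claim that $\CC(\cY_T)\simeq A_T$. This can be checked after base change to a $k$-scheme of finite type mapping to $\bG$. Then $\cY(P)$ becomes the closed subfunctor $\{hP: h^{-1}g\sigma(h)\in P\}$ of $L_T/P$. Its geometric fibers are empty outside $\cY_T$, and they are isomorphic to $G_T/P(\bF_q)$ over $\cY_T$. Exhaust $L_T/P$ by projective varieties, compatibly in $P$, and form the limit over $P$ of the direct images of $\Lambda$. This gives an inverse sequence of constructible complexes. By proper base change, their stalks at a point of $\cY_T$ are the cochain complexes of finite subcomplexes exhausting the building of $G_T$. The building is contractible, so by noetherian induction the sequence is pro-isomorphic to the constant sheaf on $\cY_T$. This proves the claim.

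Consequently the total fiber of $A$ is $\CC([\bG],j_!\Lambda)$, where $j$ is the inclusion of the complement of $\bigcup_v\cY_{\{v\}}$. The map $X_\infty\to[\bG]$ is a pullback of $BI\to BL$. Its fiber $L/I$ is connected and ind-proper, and its cohomology sheaves are constant. So the lowest degree in which $j_!\Lambda$ has cohomology does not change on passing to $X_\infty$. There the cohomology is $\lim_\Omega\CC(X_\Omega,\partial X_\Omega)$, which lies in $D^{\geq r+m}$ by hypothesis. \hfill$\Box$

\section{Proof of the Main Theorem}

In view of Proposition \ref{P:1}, it remains to prove the following.

\begin{proposition}\label{P:2}
For every bound $\Omega$ we have $H^i(X,\partial X;\Lambda)=0$ for $i<r+m$.
\end{proposition}

Enlarging $N$ replaces $X$ by a finite Galois cover, and vanishing for the cover implies vanishing for $X$. So we assume that the support $\Sigma$ of $N$ is nonempty and that $\cG$ is reductive over $C^\circ=C\setminus(S\cup\Sigma)$. Let $\widehat X\to X$ classify the $\varphi$-invariant trivializations of $\cE$ on the formal neighborhood of $\Sigma$ that extend the level structure. It is a torsor under a pro-$p$ group.

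We use the following standard facts (\cite{Va}, \cite[\S2]{La}, \cite{AH}). The stack $X$ is locally of finite type, and each quasi-compact open substack becomes a separated scheme at a finite stage of $\widehat X$. The stack $X$ is \'etale locally modeled on the union of Schubert varieties given by $\Omega$, through a smooth map to the quotient of this union by a finite-dimensional quotient of $I$. Thus the locus $X_w$ of position $w$ is smooth of dimension $|w|$. If $\omega$ is the dualizing complex of $X$, then
\begin{equation}\label{E:omega}
\omega|_{X_w}\ \text{has constant cohomology sheaves, in degrees}\ \leq-2|w|.
\end{equation}

Let $F$ be the completed algebraic closure of $k((u))$. We work with diamonds over $F$ and their \'etale cohomology \cite{Sch}, and $R$ denotes a perfectoid $F$-algebra. Passing from a scheme of finite type to its analytification preserves cohomology and duality (\cite{Hu}, \cite[\S27]{Sch}).

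Choose a uniformizer $t$ at each place of $S\cup\Sigma$. Then $L$ is the loop group of $G'=\prod_{v\in S}\mathrm R_{K_v/\bF_q((t))}G$, and $I$ comes from an Iwahori model $\cG'$ of $G'$. A $\cG$-torsor on the residue discs of $S$ in $C^{\an}_R$ is the same as a $\cG'$-torsor on the open unit disc $\bD_R$. Let $\bD_R^*$ be the punctured disc. We will use four known results.

\vskip1mm

\noindent(a) \cite[\S\S III.2, III.5, V.2]{FS} The stack of $G'$-torsors with Frobenius structure on $\bD^*_R$ is stratified by the $\sigma$-conjugacy classes of elements $b\in L(k)$. It is an increasing union of open substacks with finitely many strata. The stratum of $1$ is open and is isomorphic to $BG_S$. The stratum of $b$ is $B\widetilde G_b$, where $\widetilde G_b$ is an extension of a locally pro-$p$ group $G_b$ by a group $\widetilde G_b^{\circ}$. For any $\widetilde G_b^\circ$-torsor $f$ we have $Rf_!\Lambda\simeq\Lambda[-2d_b]$, where $d_b=\langle2\rho,\nu_b\rangle$ and $\nu_b$ is the Newton point.

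\vskip1mm

\noindent(b) (\cite[Theorem 3.7]{He}, \cite{HZ}) Every class contains an element $b$ representing some $w_b\in\prod\mathsf W_v$ with $|w_b|=d_b$. We always choose $b$ in this way.

\vskip1mm

\noindent(c) \cite[Theorem H]{LH2} Vector bundles on $C_R$ and on $C_R^{\an}$ form equivalent categories. So shtukas can be glued from their restrictions to $(C\setminus S)^{\an}_R$ and $\bD_R$ (cf. {\it loc.\ cit.}, Theorem D).

\vskip1mm

\noindent(d) \cite[\S\S2, 4]{LH1} Let $M$ classify $\cG'$-torsors on $\bD_R$ with a trivialization $\iota$ over $\bD^*_R$, such that the Frobenius $\sigma$ of the trivial torsor is meromorphic at $t=0$ with position in $\Omega$. The functor $\mathfrak M=\{gI: g^{-1}\sigma(g)\in I\Omega I\}$ is a formal scheme, locally formally of finite type over $\bF_q$, and $M$ is the generic fiber of $\mathfrak M\widehat\otimes\mathcal O_F$.

\vskip1mm

The same holds with $S$ replaced by any subset $T$.

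\begin{lemma}\label{L:conv}
Let $(\mathcal P,\varphi)$ be a vector bundle or a torsor on $\bD_R$, with a Frobenius structure that is meromorphic at $t=0$.

{\rm(i)} An isomorphism $\psi$ with the constant object $b\sigma$ over $0<|t|\leq\varrho$ extends uniquely to $\bD^*_R$.

{\rm(ii)} If $R$ is an algebraically closed field and $b=1$, then every such isomorphism over $R((t))$ converges on $\bD_R^*$.
\end{lemma}

\begin{proof}
(i) We have $\sigma^*\psi=b^{-1}\psi\varphi$, and the right side is defined for $0<|t|\leq\varrho$. Since $R$ is perfect, $\psi$ extends to $0<|t|\leq\varrho^{1/q}$. Now iterate.

(ii) Using a faithful representation and a convergent change of basis, we may assume that $\sigma(\psi)=\psi\Phi$. Here $\psi=\sum\psi_jt^j$ and $\Phi=\sum\Phi_jt^j$ lie in $\mathrm{GL}_n(R[[t]])$, and $|\Phi_j|\leq c^{j+1}$ for some $c\geq1$. If $|\psi_i|\leq c^{i+1}$ for all $i<j$, then $|\psi_j|^q\leq\max(c|\psi_j|,c^{j+2})$, whence $|\psi_j|\leq c^{j+1}$. So $\psi$ converges near $0$, and (i) applies.
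\end{proof}

Let $U_T\subset X^{\an}$ be the open locus where $(\cE,\varphi)$ is trivial on the punctured discs at all $v\in T$. By Lemma \ref{L:conv}(ii) it contains $X_T^{\an}$.

\begin{lemma}\label{L:tube}
Restriction gives an isomorphism $\CC(U_T)\simeq\CC(X_T^{\an})=\CC(X_T)$.
\end{lemma}

\begin{proof}
Take $M$ and $\mathfrak M$ as in (d), for the set $T$. Let $M^0\subset M$ be the generic fiber of $\mathfrak M_{\rm red}\widehat\otimes\mathcal O_F$. Its geometric points are those at which $\iota$ is meromorphic. By (c), the $G_T$-torsor of trivializations over $U_T$ is a product $E\times M$. Here the $M$-component is the restriction to the discs at $T$, and the $E$-component is obtained by gluing in the trivial torsor on these discs. By Lemma \ref{L:conv}(ii), the preimage of $X_T^{\an}$ is $E\times M^0$. By descent, it suffices to show that $\CC(E\times M)\simeq\CC(E\times M^0)$ for an arbitrary small v-stack $E$ over $F$.

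This is local on $\mathfrak M$, so let $\mathfrak M$ be affine, with $\mathfrak M_{\rm red}$ defined by $h_1,\dots,h_s$. The affinoids
\[
M_n=\{\,|h_1|,\dots,|h_s|\leq|u|^{q^{-n}}\},\qquad n\in\bZ,
\]
have union $M$ and intersection $M^0$. The groups $H^i(M_n)$ are finite \cite{Be}. The Frobenius automorphism of $F$ identifies each inclusion $M_n\subset M_{n+1}$ with the next one. So the system $H^i(M_n)$ is given by iterating one endomorphism of a finite vector space. By Fitting's lemma, the inverse system for $n\to+\infty$ is pro-isomorphic to the direct limit for $n\to-\infty$, which is $H^i(M^0)$. Since $M_n$ and $M^0$ are quasi-compact and separated, the K\"unneth formula completes the proof.
\end{proof}

For $b$ as in (b), let $\Ig_b(R)$ be the set of shtukas $(\cE,\varphi)$ over $R$ equipped with a $\varphi$-invariant formal trivialization along $\Sigma$ and a trivialization over $\bD_R$ in which $\varphi=b\sigma$. The next lemma is the key step.

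\begin{lemma}\label{L:Ig}
The functor $\Ig_b$ is a partially proper locally spatial diamond, and $H^i_c(\Ig_b,\Lambda)=0$ for $i>d_b$.
\end{lemma}

\begin{proof}
See the appendix.
\end{proof}

\noindent\textit{Proof of Proposition \ref{P:2}.} Let $Z$ be the complement of $\bigcup_vU_{\{v\}}$ in $X^{\an}$, and let $\widehat Z$ be its preimage in $\widehat X^{\an}$. By Lemma \ref{L:tube} and Mayer--Vietoris, $\CC(X,\partial X)$ computes the cohomology of $X^{\an}$ with supports in $Z$. By Verdier duality, applied to quasi-compact open substacks of $X$ at finite level, this is dual to the invariants of a pro-$p$ group on $\CC_c(\widehat Z,\omega)$. So it suffices to show that
\begin{equation}\label{E:goal}
\CC_c(\widehat Z,\omega)\in D^{\leq-r-m}.
\end{equation}

The space $\widehat Z$ is stratified by the loci $Y=Y_{w,b}$ where $\varphi$ has position $w$ and the restriction to the punctured discs has type $b$. Here every component $b_v$ is a nontrivial class. By Lang's theorem, $b_v$ lies in no standard parahoric. So the $v$-component of $w_b$ involves all $r_v+1$ orbits of simple reflections, and therefore
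\[
d_b=|w_b|\geq r+m.
\]
Cohomology with compact supports commutes with increasing unions of open sets. Hence, by excision and \eqref{E:omega}, the claim \eqref{E:goal} follows from
\begin{equation}\label{E:stratum}
\CC_c(Y)\in D^{\leq2|w|-d_b}.
\end{equation}

To prove \eqref{E:stratum}, let $\widetilde Y\to Y$ be the $\widetilde G_b$-torsor of isomorphisms with $b\sigma$ over $\bD^*_R$. Gluing as in (c) gives
\[
\widetilde Y\simeq\Ig_b\times M_{w,b}.
\]
Here $M_{w,b}$ classifies $\cG'$-torsors on $\bD_R$, trivialized over $\bD^*_R$, for which $b\sigma$ is meromorphic of position $w$. After enlarging $F$, we may assume that there is a point $x_0\in\Ig_b(F)$. Then $M_{w,b}$ is the fiber of $\widetilde Y$ over $x_0$, so it is a partially proper locally spatial diamond.

The resulting map $f\colon M_{w,b}\to\widehat X_w^{\an}$ is injective. Indeed, an isomorphism between the images of two points restricts to an automorphism of $x_0$ over $(C\setminus S)^{\an}_R$. This automorphism is the identity on the formal neighborhood of $\Sigma$, hence everywhere. An injection has relative transcendence dimension zero, so $Rf_!\Lambda$ is concentrated in degree $0$ \cite[\S22]{Sch}. As $\dim X_w=|w|$, we get $\CC_c(M_{w,b})\in D^{\leq2|w|}$. By Lemma \ref{L:Ig} and the K\"unneth formula, $\CC_c(\widetilde Y)\in D^{\leq2|w|+d_b}$.

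By (a), the $G_b$-torsor $Y'=\widetilde Y/\widetilde G_b^\circ$ over $Y$ satisfies $\CC_c(Y')\in D^{\leq2|w|-d_b}$. The trivial representation of $G_b$ has a left resolution by direct sums of copies of $C_c^\infty(G_b,\Lambda)$. Accordingly, the constant sheaf on $Y$ has a left resolution by direct sums of copies of the $!$-direct image of $\Lambda$ from $Y'$. Since $\CC_c(Y,\cdot)$ has finite cohomological dimension and commutes with direct sums, \eqref{E:stratum} follows. This proves the proposition, and with it the Main Theorem. \hfill$\Box$

\section{Examples and Extensions}

We use the fact that $\Gamma$ is of type $F_{r-1}$. For isotropic $G$ this is proved in \cite{BKW}, and for anisotropic $G$ the group $\Gamma$ acts properly and cocompactly on the building.

\vskip2mm

\noindent\textit{Proof of Corollary A.} It suffices to compare levels $N\leq N'$ with the same support. Let $\bG'\subset\bG$ be the corresponding groups. By \eqref{E:onto}, the quotient $\bG/\bG'$ is a connected unipotent group. Hence $\CC(B\bG)\simeq\CC(B\bG')$, and $\CC([\bG])\simeq\CC([\bG'])$ by \eqref{E:HH}. By the Main Theorem, the inclusion $\Gamma(N')\subset\Gamma(N)$ is an isomorphism on mod $\ell$ homology in degrees $i<r$, for every $\ell\neq p$. The index is a power of $p$, so the map
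\[
H_i(\Gamma(N'),\bZ[1/p])\longrightarrow H_i(\Gamma(N),\bZ[1/p])
\]
is split surjective. Its kernel is a finitely generated $\bZ[1/p]$-module that is divisible by every $\ell\ne p$, and so is zero. \hfill$\Box$

\vskip2mm

\noindent\textbf{Example 1.} \textit{The map \eqref{E:main} need not be surjective on $H^r$.} Let $G=\mathrm{SL}_1(D)$ for a central division algebra $D$, and let $N=nw$ for a place $w\notin S$ and $n\geq1$. Then $\Gamma(N)$ acts freely and cocompactly on a building of dimension $r$. Its Euler characteristic is nonzero \cite{Se}, so it is unbounded as $n\to\infty$. The mod $\ell$ Betti numbers below degree $r$ do not depend on $n$, so $\dim H^r(\Gamma(N),\Lambda)$ is unbounded. But the source of \eqref{E:main} has finite cohomology groups that do not depend on $n$. \hfill$\Box$

\vskip2mm

For Corollary B the idea is to descend from a constant field extension over which $G$ is quasi-split. The Main Theorem supplies the transfer that makes this possible.

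\vskip2mm

\noindent\textit{Proof of Corollary B.} Take $N=0$ and $S$ so large that $r\geq3$. Put $K^{(n)}=K\bF_{q^n}$ and $\Gamma_n=\bG(\bF_{q^n})$, and define $[\bG]_n$ using $\sigma^n$ in place of $\sigma$. By Steinberg's theorem, $G$ is quasi-split over $K^{(n)}$ for all sufficiently divisible $n$.

By Lemma \ref{L:loc}, \eqref{E:bar} and the Main Theorem over $K^{(n)}$, the fiber of $\CC([\bG]_n)\to\CC(\Gamma_n)$ lies in $D^{\geq4}$. By d\'evissage,
\begin{equation}\label{E:low}
H^i([\bG]_n,\bZ/\ell^a)\simeq H^i(\Gamma_n,\bZ/\ell^a)\qquad\text{for}\ i\leq2.
\end{equation}
Suppose that $i\geq1$ and that $\bG$ has no cohomology in degrees strictly between $0$ and $i$. Then all classes in $H^i(\bG)$ are primitive, and the spectral sequence $H^j(\bG^s\times\bG)\Rightarrow H^{s+j}([\bG]_n)$ gives
\begin{equation}\label{E:inv}
H^i([\bG]_n,\bZ/\ell^a)=H^i(\bG,\bZ/\ell^a)^{\sigma^n}.
\end{equation}

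We first show that $H^1(\bG,\Lambda)=0$ for large $S$. Adding a place $v$ to $S$ enlarges $\bG$, and the quotient is an affine flag variety, which is connected and has $H^1=0$. So restriction is injective on the finite groups $H^1(\bG,\Lambda)$, and these groups stabilize as $S$ grows. By \eqref{E:low} and \eqref{E:inv}, the stable value is $\mathrm{Hom}(G(K^{(n)}),\Lambda)$ for sufficiently divisible $n$. This is zero, because $G$ is quasi-split over $K^{(n)}$ and so $G(K^{(n)})$ is perfect.

Thus, for large $S$, formula \eqref{E:inv} holds for $i=2$. With $B=\varinjlim_aH^2(\bG,\bZ/\ell^a)$ we obtain, for every $n$, a $\sigma$-equivariant isomorphism
\[
\mathrm{Hom}(H_2(\Gamma_n,\bZ),\bQ_\ell/\bZ_\ell)\simeq B^{\sigma^n}.
\]
The map $B\Gamma_1\to B\Gamma_n$ extends to the map $[\bG]_1\to[\bG]_n$ given by $g\mapsto g\sigma(g)\cdots\sigma^{n-1}(g)$. On primitive classes the latter induces $\nu=1+\sigma+\dots+\sigma^{n-1}$. Put $V_n=H_2(G(K^{(n)}),\bZ)\otimes\bZ_\ell$. Dualizing and passing to the limit over $S$, we find that
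\begin{equation}\label{E:codesc}
V_1\simeq V_n/(\sigma-1)V_n,\ \text{and the natural map}\ V_1\to V_n\ \text{is induced by}\ \nu.
\end{equation}

The groups $K_2$ behave in the same way. By \cite{Ta}, $K_2(K^{(n)})$ is a torsion group without $p$-torsion, and its $\ell$-part is $V'_n=H^1(K^{(n)},\bQ_\ell/\bZ_\ell(2))$. Moreover, $H^2(K^{(n)},\bQ_\ell/\bZ_\ell(2))=0$. By the Hochschild--Serre sequence, $\sigma^n-1$ is surjective on $H^1(Kk,\bQ_\ell/\bZ_\ell(2))$ with kernel $V_n'$, for all $n$. It follows that $V_1'$ injects into $V_n'$, and that $\nu$ maps $V'_n/(\sigma-1)V'_n$ isomorphically onto $V_1'$.

The Brylinski--Deligne extension gives $\sigma$-equivariant maps $\beta_n\colon V_n\to V_n'$, compatible with field extensions. Choose $n$ so that $G$ is quasi-split over $K^{(n)}$. By \cite{Ma} and \cite{De}, the Schur multiplier of a long root subgroup $\mathrm{SL}_2(K^{(n)})$ maps onto that of $G(K^{(n)})$. On this subgroup the extension is the standard one \cite{BD}. The map $H_2(\mathrm{SL}_2(K^{(n)}),\bZ)\to K_2(K^{(n)})$ is surjective, and its kernel is the cube of the fundamental ideal of the Witt ring (\cite{Su}, \cite{Mo}), which vanishes for a global function field. So $\beta_n$ is an isomorphism. By \eqref{E:codesc} and the preceding paragraph, $\beta_1$ is an isomorphism too. This holds for every $\ell\neq p$, which proves the corollary. \hfill$\Box$

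\vskip2mm

\noindent\textbf{Example 2.} Let $D$ be the division algebra of degree $6$ with invariants $\frac12,\frac12,\frac13,\frac23$ at four places and $0$ elsewhere. The group $\mathrm{SL}_1(D)$ is anisotropic over $K$ and isotropic at every place. So $H_2(\mathrm{SL}_1(D),\bZ)[1/p]\simeq K_2(K)$. \hfill$\Box$

\vskip2mm

It is natural to ask whether Corollary B holds without inverting $p$, so that the Brylinski--Deligne extension is universal. Our argument depends on \'etale duality with coefficients prime to $p$, and it leaves this question open.

\vskip7mm

\centerline{\sc Appendix. Igusa varieties and the Sato Grassmannian.}

\vskip3mm

We prove Lemma \ref{L:Ig} by showing that a finite cover of $\Ig_b$ is the complement of a point in the space of bounded points of an affine scheme of dimension at most $d=d_b$. The use of the Krichever correspondence for shtukas goes back to Drinfeld \cite{Dr}. For the Sato Grassmannian see \cite{SW}, and \cite{AMP} for arbitrary base fields.

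Let $\mathcal B$ be the functor on $k$-algebras that classifies $\cG$-torsors $\cE$ on $C$ with a trivialization $\psi$ on the formal neighborhood of $S'=S\cup\Sigma$. Equivalently, it classifies torsors on $C^\circ$ trivialized on the punctured formal neighborhood of $S'$. In particular $L$ acts on $\mathcal B$. Let $\mathcal I\subset\mathcal B$ be defined by $b\sigma(x)=x$. Then $\Ig_b(R)$ is the set of points of $\mathcal I(R)$ for which $\psi$ converges on the discs at $S$.

\vskip2mm

\noindent\textit{Dimension.} Forgetting $\psi$ gives a map from $\mathcal I$ to the stack of shtukas of position $w_b$, which has dimension $d$. By the Dieudonn\'e--Manin theorem, morphisms of isocrystals do not change under an extension of algebraically closed fields. So $\psi$ is defined over any algebraically closed field over which the shtuka is defined. Hence
\begin{equation}\label{E:trdeg}
\text{all points of}\ \mathcal I\ \text{have transcendence degree}\leq d\ \text{over}\ k.
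\end{equation}

\vskip2mm

\noindent\textit{The cone.} Fix a closed embedding $\cG\to\mathrm{GL}(\cV)$, where $\cV$ is a vector bundle on $C$. Put $\cH=\bigoplus_{v\in S'}(\cV\otimes K_v)\widehat\otimes k$. Let $\tau$ act on $\cH$ as $b\sigma$ at $S$ and as $\sigma$ at $\Sigma$. This makes $\cH$ an isocrystal over $k((t))$. By Dieudonn\'e--Manin, it has a basis that $\tau$ permutes up to powers of $t$. Multiplying these vectors by all powers $t^n$, we obtain a topological $k$-basis $(f_i)_{i\in\Xi}$ with $\tau f_i=f_{\tau i}$. Let $\deg i$ be the exponent $n$ that occurs in $f_i$. The differences $\deg\tau i-\deg i$ are bounded.

Let $e$ run through the subsets of $\Xi$ that differ from $\{i:\deg i\geq0\}$ by a finite set, and let $\cH_e$ be the closed span of the $f_i$ with $i\in e$. The Sato Grassmannian is covered by charts indexed by these subsets. The chart $e_0$ consists of the complements $W$ to $\cH_{e_0}$. Such a $W$ has a unique basis of the form
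\[
f_j+\sum_{i\in e_0}a_{ij}f_i\qquad(j\notin e_0).
\]
The Pl\"ucker coordinate $z_e/z_{e_0}$ is, up to sign, the minor of $(a_{ij})$ with rows $e_0\setminus e$ and columns $e\setminus e_0$. It is zero if these two sets differ in size. Each $a_{ij}$ is such a minor, so the $z_e$ define a closed immersion into $(\mathrm{Spec}\,k[z_e]\setminus\{0\})/\mathbb G_m$.

To $x=(\cE,\psi)\in\mathcal B$ attach the subspace $W_x=\psi(H^0(C^\circ,\cV_\cE))$, where $\cV_\cE$ is the vector bundle associated with $\cE$. The map $x\mapsto W_x$ is a closed immersion. For $\mathrm{GL}(\cV)$ this is the Krichever correspondence: the image consists of the subspaces stable under $\mathcal O(C^\circ)$, and the bundle is recovered from the filtration of $W$ by pole order. A reduction to $\cG$ is a section over $C^\circ$ of a bundle with fiber $\mathrm{GL}(\cV)/\cG$, prescribed on the punctured formal neighborhood of $S'$. This fiber is affine, since $\cG$ is reductive over $C^\circ$. So the section exists exactly when certain Laurent series are regular functions on $C^\circ$. That is a closed condition, and the section is then unique.

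We have $W_{b\sigma(x)}=\tau W_x$. Up to a common factor, $z_{\tau e}(\tau W)=\epsilon_ez_e(W)^q$, with signs $\epsilon_e$ that do not depend on $W$. Let $V\subset\mathrm{Spec}\,k[z_e]$ be the reduced closed subscheme cut out in the affine cone over $\mathcal B$ by the equations
\begin{equation}\label{E:cone}
z_{\tau e}=\epsilon_ez_e^{\,q}.
\end{equation}
Then $V$ is affine, and $V\setminus\{0\}\to\mathcal I_{\rm red}$ is an $\bF_q^\times$-torsor.

\begin{lemma}\label{L:bdd}
Let $R$ be a perfectoid $F$-algebra. A point $z\in(V\setminus\{0\})(R)$ lies over $\Ig_b(R)$ if and only if all $z_e$ are power-bounded.
\end{lemma}

\begin{proof}
Suppose that $z$ lies over $\Ig_b(R)$. Power-boundedness can be checked at geometric points, so let $R$ be an algebraically closed field, and choose $e_0$ with $z_{e_0}\neq0$. The trivialization $\psi$ converges on the discs at $S$ by assumption, and on those at $\Sigma$ by Lemma \ref{L:conv}(ii).

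Fix a radius $\varrho<1$ in $|R^\times|$. Let $\cH(\varrho)$ and $\cH_{e_0}(\varrho)$ be the Banach spaces of series that converge on $|t|=\varrho$. Let $W(\varrho)$ be the Banach space of sections of $\cV_\cE$ on the complement of the discs $|t|<\varrho$. By GAGA, the map $W(\varrho)\to\cH(\varrho)/\cH_{e_0}(\varrho)$ has the same kernel and cokernel as $W_x\to\cH/\cH_{e_0}$. Indeed, if $\cH_{e_0}$ is replaced by the lattice given by $\cV$, which differs from it in finitely many dimensions, then both maps compute $H^*(C,\cV_\cE)$. So the first map is bijective, and its inverse is bounded by the open mapping theorem. This gives a constant $c$ with
\[
|a_{ij}|\leq c^{\,1+|\deg i|+|\deg j|}.
\]

Fix $e$. The set $\tau^ne$ differs from $e_0$ in $O(n)$ indices, each of degree $O(n)$ in absolute value. So the corresponding minor is at most $c^{O(n^2)}$. By \eqref{E:cone},
\[
|z_e|^{q^n}=|z_{\tau^ne}|\leq|z_{e_0}|\,c^{O(n^2)}.
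\]
Letting $n\to\infty$, we get $|z_e|\leq1$.

Conversely, suppose that all $z_e$ are power-bounded. Working locally on $\mathrm{Spa}\,R$, we may assume that some $z_{e_0}$ is a unit. Then the $a_{ij}$ form a bounded set, so every element of $W_x$ converges on the punctured unit discs. Again locally, and for large $n$, we can choose global sections $s_1,s_2,\dots$ of $\cV_\cE(nS')$ that form a basis along $S$. The sections $t^ns_i$ form a basis of $\cV_\cE$ on small discs around $S$, and their images under $\psi$ converge. So $\psi$ converges near $t=0$, and hence on $\bD_R$ by Lemma \ref{L:conv}(i).
\end{proof}

\noindent\textit{Proof of Lemma \ref{L:Ig}.} Let $V^\circ$ be the functor $R\mapsto V(R^\circ)$. By Lemma \ref{L:bdd},
\[
\Ig_b=(V^\circ\setminus\{0\})/\bF_q^\times,
\]
and the action is free. Write $V=\varprojlim V_j$, where the $V_j$ are the spectra of the finitely generated subalgebras of $\mathcal O(V)$. Every generic point of $V_j$ lifts to $V$, so $\dim V_j\leq d$ by \eqref{E:trdeg}.

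The diamond $V_j^\circ$ is the canonical compactification of the generic fiber of $V_j\widehat\otimes\mathcal O_F$. A constant family has no vanishing cycles, so $\CC(V_j^\circ)=\CC(V_j)$ by \cite[Theorem 3.5.13]{Hu}. This lies in $D^{\leq d}$ by Artin's vanishing theorem. Hence $V^\circ=\varprojlim V_j^\circ$ is a proper spatial diamond with $\CC_c(V^\circ)=\CC(V^\circ)\in D^{\leq d}$.

The complex $\CC_c(V^\circ\setminus\{0\})$ is the fiber of the split surjection $\CC(V^\circ)\to\Lambda$ given by restriction to $0$, so it lies in $D^{\leq d}$. The same is true of its homotopy coinvariants under $\bF_q^\times$, which compute $\CC_c(\Ig_b)$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AMP} A.~\'Alvarez V\'azquez, J.~M.~Mu\~noz Porras, F.~J.~Plaza Mart\'in, {\it The algebraic formalism of soliton equations over arbitrary base fields}, arXiv:alg-geom/9606009.

\bibitem{AH} E.~Arasteh Rad, U.~Hartl, {\it Uniformizing the moduli stacks of global $G$-shtukas}, Int. Math. Res. Not. (2021).

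\bibitem{Be} V.~Berkovich, {\it Finiteness theorems for vanishing cycles of formal schemes}, Israel J. Math. {\bf 210} (2015).

\bibitem{BD} J.-L.~Brylinski, P.~Deligne, {\it Central extensions of reductive groups by $K_2$}, Publ. Math. IH\'ES {\bf 94} (2001).

\bibitem{BKW} K.-U.~Bux, R.~K\"ohl, S.~Witzel, {\it Higher finiteness properties of reductive arithmetic groups in positive characteristic: the Rank Theorem}, Ann. of Math. {\bf 177} (2013).

\bibitem{CS} A.~Caraiani, P.~Scholze, {\it On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. {\bf 199} (2024).

\bibitem{De} V.~Deodhar, {\it On central extensions of rational points of algebraic groups}, Amer. J. Math. {\bf 100} (1978).

\bibitem{Dr} V.~Drinfeld, {\it Commutative subrings of certain noncommutative rings}, Funct. Anal. Appl. {\bf 11} (1977).

\bibitem{DF} W.~Dwyer, E.~Friedlander, {\it Topological models for arithmetic}, Topology {\bf 33} (1994).

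\bibitem{FS} L.~Fargues, P.~Scholze, {\it Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{Fr} E.~Friedlander, {\it \'Etale Homotopy of Simplicial Schemes}, Princeton Univ. Press, 1982.

\bibitem{GL} D.~Gaitsgory, J.~Lurie, {\it Weil's Conjecture for Function Fields, Volume I}, Princeton Univ. Press, 2019.

\bibitem{Ga} H.~Garland, {\it $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. {\bf 97} (1973).

\bibitem{Ha1} G.~Harder, {\it \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. {\bf 274/275} (1975).

\bibitem{Ha2} G.~Harder, {\it Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern}, Invent. Math. {\bf 42} (1977).

\bibitem{He} X.~He, {\it Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. {\bf 179} (2014).

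\bibitem{HZ} X.~He, R.~Zhou, {\it On the connected components of affine Deligne--Lusztig varieties}, Duke Math. J. {\bf 169} (2020).

\bibitem{Hei} J.~Heinloth, {\it Uniformization of $\mathcal G$-bundles}, Math. Ann. {\bf 347} (2010).

\bibitem{Hu} R.~Huber, {\it \'Etale Cohomology of Rigid Analytic Varieties and Adic Spaces}, Vieweg, 1996.

\bibitem{La} V.~Lafforgue, {\it Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. {\bf 31} (2018).

\bibitem{LH1} S.~D.~Li-Huerta, {\it Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem{LH2} S.~D.~Li-Huerta, {\it Courbes et fibr\'es vectoriels en th\'eorie de Hodge $z$-adique globale}, arXiv:2602.04978.

\bibitem{Ma} H.~Matsumoto, {\it Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. {\bf 2} (1969).

\bibitem{Mo} F.~Morel, {\it $\mathbb A^1$-Algebraic Topology over a Field}, Lecture Notes in Math. 2052, Springer, 2012.

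\bibitem{OAI} OpenAI, {\it The Margulis--Platonov conjecture over global function fields}, preprint (2026), github.com/openai/math.

\bibitem{PaR} G.~Pappas, M.~Rapoport, {\it Twisted loop groups and their affine flag varieties}, Adv. Math. {\bf 219} (2008).

\bibitem{PlR} V.~Platonov, A.~Rapinchuk, {\it Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem{PoR} T.~Pollio, A.~Rapinchuk, {\it The multinorm principle for linearly disjoint Galois extensions}, J. Number Theory {\bf 133} (2013).

\bibitem{Pr} G.~Prasad, {\it Strong approximation for semi-simple groups over function fields}, Ann. of Math. {\bf 105} (1977).

\bibitem{PR} G.~Prasad, A.~Rapinchuk, {\it Computation of the metaplectic kernel}, Publ. Math. IH\'ES {\bf 84} (1996).

\bibitem{Qu} D.~Quillen, {\it On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. {\bf 96} (1972).

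\bibitem{Ri} T.~Richarz, {\it Affine Grassmannians and geometric Satake equivalences}, Int. Math. Res. Not. (2016).

\bibitem{Sch} P.~Scholze, {\it \'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem{SW} G.~Segal, G.~Wilson, {\it Loop groups and equations of KdV type}, Publ. Math. IH\'ES {\bf 61} (1985).

\bibitem{Se} J.-P.~Serre, {\it Cohomologie des groupes discrets}, in: Prospects in Mathematics, Princeton Univ. Press, 1971.

\bibitem{Su} A.~Suslin, {\it Torsion in $K_2$ of fields}, $K$-Theory {\bf 1} (1987).

\bibitem{Ta} J.~Tate, {\it Relations between $K_2$ and Galois cohomology}, Invent. Math. {\bf 36} (1976).

\bibitem{Va} Y.~Varshavsky, {\it Moduli spaces of principal $F$-bundles}, Selecta Math. {\bf 10} (2004).

\end{thebibliography}

\end{document}
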